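\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\der}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\bD}{\mathbf D}
\newcommand{\bT}{\mathbf T}
\newcommand{\bL}{\mathbf L}
\newcommand{\bY}{\mathbf Y}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Geodesic X-ray tomography without a metric}
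\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a simple manifold with an arbitrary smooth affine connection, a tensor field of any rank is determined up to the natural gauge by its attenuated integrals over geodesics. No metric, analyticity or convex foliation is needed. We also show that in every dimension $n\geq3$ the conclusion can fail for a smooth positive weight, already for functions. The uniqueness theorem rests on a local result that requires only one convex direction.
\end{abstract}

\maketitle

\section{Introduction}

An affine connection $\nabla$ on a compact manifold $M$ with boundary provides a family of parametrized curves, its geodesics, and with it an X-ray transform. Let $f$ be a symmetric $m$-tensor field with values in a complex vector space, and let the attenuation $A$ be a matrix-valued one-form. We view both as functions on $TM$ and set
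\begin{equation}
I_Af(\gamma)=\int Q(t)f(\gamma(t),\dot\gamma(t))\,\der t,
\qquad \dot Q=QA(\dot\gamma),\quad Q(0)=\mathrm{Id},
\end{equation}
for geodesics $\gamma$ between boundary points. If $X$ is the geodesic vector field and $h$ is a tensor field vanishing on $\partial M$, then $I_A((X+A)h)=0$. The basic question is whether these are the only fields in the kernel.

The classical setting for this question is a simple family of curves. We call $(M,\nabla)$ \emph{simple} if $M$ is a compact smooth domain in a larger manifold $M'$ with connection so that
\begin{itemize}
\item every $\exp_x$ is a diffeomorphism from a star-shaped open set onto $M'$,
\item the geodesic joining two points of $M$ stays in $M$, and
\item $\partial M$ is strictly convex.
\end{itemize}
Torsion does not affect geodesics, so we take all connections torsion-free. All objects are smooth unless stated otherwise.

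In the plane, Mukhometov's uniqueness theorem for functions applies to arc length integrals over any simple family of curves~\cite{Mu}. In higher dimensions the known arguments need more. Energy identities use a metric, and curvature conditions when $m\geq2$~\cite{Sh,PSU}. Analytic microlocal methods treat analytic and generic families~\cite{FSU,MST}. The third approach iterates a local uniqueness result along a strictly convex foliation~\cite{UV,PSUZ}, as Ilmavirta, Lehtonen and Salo did for piecewise constant functions~\cite{ILS}. However, a simple manifold need not have such a foliation~\cite{Am,La}.

Our first result is that for connections simplicity alone is enough.

\begin{theorem}
\label{thm:main}
Let $(M,\nabla)$ be simple with $\dim(M)\geq2$, let $A$ be any attenuation, and let $f$ be a symmetric tensor field of rank $m\geq0$. If $I_Af=0$, then $f=(X+A)h$ for a symmetric tensor field $h$ of rank $m-1$ with $h|_{\partial M}=0$. For $m=0$ this means that $f\equiv0$.
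\end{theorem}

The second result is that simplicity is not enough if the weight along the curves is arbitrary.

\begin{theorem}
\label{thm:counter}
For every $n\geq3$ there are a simple connection on a closed ball $M\subset\R^n$, a smooth weight $w>0$ on $TM\setminus0$ with $w(x,\lambda v)=w(x,v)$, and a nonzero $f\in C_c^\infty(\operatorname{int}M)$ so that
\begin{equation}
\int w(\gamma,\dot\gamma)f(\gamma)\,\der t=0
\end{equation}
for all geodesics $\gamma$. For $n=3$ there is also such an example in which the connection comes from a simple Riemannian metric.
\end{theorem}

Theorem~\ref{thm:main} includes Levi-Civita connections; see~\cite{PSU} for the Riemannian theory. For a general connection the geodesic flow has no variational structure, and for $n\geq3$ the result appears to be new even when $m=0$ and $A=0$. It follows from theorem~\ref{thm:key}, which uses only geodesics close to one family of dimension $n-1$. Section~\ref{sec:cor} has consequences for Lorentzian metrics and for piecewise constant functions with unknown tilings.

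Boman constructed a smooth positive weight with a kernel in the plane~\cite{Bo}, and we use his idea of oscillating layers. For lines in higher dimensions, smooth positive weights give injective transforms~\cite{UV} and the counterexamples of~\cite{GN} are not smooth. Theorem~\ref{thm:counter} shows that the foliation condition in the weighted results of~\cite{UV,PSUZ} cannot be replaced by simplicity. Both of our theorems are linear and concern geometries without conjugate points. We do not resolve the nonlinear boundary rigidity problem.

The main step is a local result (lemma~\ref{lma:local}) near a hypersurface that is strictly convex in one tangent direction. We prove a Carleman estimate that forces a solution of the transport equation to extend holomorphically in the velocity, and hence to be a polynomial. Complex velocities are familiar in two dimensions from~\cite{ABK} and from the twistor spaces of~\cite{LM,BP}. Our estimate is modelled on Berndtsson's curvature computation for bundles of Bergman spaces~\cite{Be}. As in~\cite{ILS}, the local problem is brought to a Euclidean model by scaling. We then sweep the manifold by geodesics, as was done for analytic metrics in~\cite{KS}.

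\section{Preliminaries}

In this section we introduce polynomials, complex directions and Carleman weights.

\subsection{Polynomials}
\label{sec:poly}

A function $u(x,v)$ is \emph{homogeneous} of degree $d$ if $u(x,\lambda v)=\lambda^du(x,v)$ for all real $\lambda\neq0$. Symmetric $d$-tensor fields are the homogeneous polynomials in $v$ of degree $d$, and we call them simply \emph{polynomials}. The only polynomial of degree $-1$ is zero. The operator $X+A$ raises the degree by one.

Let $\sigma$ be a nonvanishing vector field whose integral curves are geodesics up to parametrization, and let $u$ be homogeneous of degree $d$ near $\sigma$. The \emph{Taylor polynomial} of $u$ along $\sigma$ is the unique polynomial $h$ of degree $d$ for which $u-h$ vanishes to order $d+1$ at $v=\sigma(x)$. Since $X$ is tangent to the line bundle spanned by $\sigma$, the function $(X+A)(u-h)$ vanishes to the same order.

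\subsection{Complex directions}

Until the end of section~\ref{sec:weights} we work on the ball $V=B(0,6)\subset\R^n$. The Christoffel symbols $\Gamma$ are defined on $\overline{B(0,7)}$, and ``small'' refers to their $C^\infty$ topology. The Euclidean structure is only auxiliary.

Let $\cS$ be the set of $v\in\C^n$ for which $\re v$ and $\im v$ are linearly independent. They span an oriented plane $P$, and we put $\varpi=\abs{\re v\wedge\im v}^{1/2}$. Choose a positive orthonormal frame $(\epsilon_1,\epsilon_2)$ of $P$ and let $\zeta=\epsilon_1+i\epsilon_2$. Every $v\in\cS$ with plane $P$ is a complex multiple of exactly one vector
\begin{equation}
\label{eq:disc}
v=\zeta+\mu\bar\zeta,\qquad\abs\mu<1.
\end{equation}
We write $s=1-\abs\mu^2$; for the vector~\eqref{eq:disc} one has $\varpi^2=s$. Thus $Z=V\times\cS/\C^*$ is a bundle of discs over the pairs $(x,P)$. Let $\bar Z$ be the corresponding bundle of closed discs over $\bar V$. The boundary circle of a disc consists of the real directions in $P$. A function is \emph{regular} if its restriction to~\eqref{eq:disc} is smooth in $(x,\zeta,\mu)$ up to $\abs\mu=1$.

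A function on $V\times\cS$ has \emph{degree} $j$ if it is multiplied by $\lambda^j$ when $v$ is multiplied by $\lambda\in\C^*$. It has \emph{type} $j$ if it is multiplied by $(\lambda/\abs\lambda)^j$. In all estimates we normalize $\varpi=1$, so that $2\leq s\abs v^2\leq4$. The $L^2$ norm of a function of type $j$ is taken with respect to $\der x\,\der P\,s^{-2}\der a$, where $\der a$ is area in the variable $\mu$. The group $SL_2(\R)$ acts on the pairs $(\re v,\im v)$. It preserves $P$, $\varpi$ and the lift of this measure to $\{\varpi=1\}$.

\subsection{Vector fields}

Let $e_k$ be the standard basis and let $\pi$ be the orthogonal projection onto $P^\perp$. We define
\begin{equation}
\begin{split}
D&=v\cdot\partial_{\bar v},\qquad\qquad Y_k=i\varpi\,(\pi e_k)\cdot\partial_{\bar v},\\
L&=\varpi^{-1}\bigl(v\cdot\partial_x-\Gamma(v,v)\cdot\partial_v-\Gamma(v,\bar v)\cdot\partial_{\bar v}\bigr).
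\end{split}
\end{equation}
The fields $D$ and $\bar D$ belong to the complexified Lie algebra of $SL_2(\R)$, so $D^*=-\bar D$. On functions of degree $j$, at the points~\eqref{eq:disc},
\begin{equation}
\label{eq:D}
D=s\partial_{\bar\mu},\qquad\bar D=s\partial_\mu+j\bar\mu.
\end{equation}
The letter $T$ will denote any of $L,Y_1,\dots,Y_n$. A \emph{linear coefficient} is a function $\varpi^{-1}v\cdot c(x,P)$ with $c$ smooth. Such a function $b$ satisfies $Db=0$, $\abs b+\abs{\bar Db}\leq C\abs v$ and $\abs{\bar Tb}\leq C\abs v^2$.

\begin{lemma}
\label{lma:fields}
The fields $T$ have the following properties.
\begin{enumerate}
\item[(a)] $[D,T]=0$ and $[\bar D,T]=\bar T$. Moreover $T^*=-\bar T-\bar b$, where $b$ is a linear coefficient, and $T\log\varpi$ is a linear coefficient.
\item[(b)] The field $\varpi T$ preserves regularity and is tangent to $\abs\mu=1$. If the boundary values of $U$ are given by a function $u(x,v)$, then those of $\varpi LU$ are $Xu$ and those of $\varpi Y_kU$ are zero.
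\item[(c)] $[T,\bar T]=W_T-\bar W_T$, where
\begin{equation}
\label{eq:W}
W_T=c_0T+\sum_kc_kY_k+c'D+c''\,\bar v\cdot\partial_{\bar v}.
\end{equation}
Here $\bar c_0,\bar c_k$ are linear coefficients, and $\varpi^2c',\varpi^2c''$ are quadratic forms in $(v,\bar v)$ depending smoothly on $(x,P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We can write $T=\varpi^{-1}\sum_jv^jK_j$ with real vector fields
\[
K_j=a_j\cdot\partial_x+(B_jv)\cdot\partial_v+(B_j\bar v)\cdot\partial_{\bar v},
\]
where the vector $a_j$ and the real matrix $B_j$ depend only on $(x,P)$. For $L$ take $a_j=e_j$ and $B_j=-\Gamma(e_j,\cdot)$. For $Y_k$ take $a_j=0$ and $B_j\xi=-\frac12(Je_j\cdot\xi)\pi e_k$, where $J$ is the projection onto $P$ followed by rotation through a right angle. Here we used $Jv\cdot v=0$ and $Jv\cdot\bar v=-2i\varpi^2$.

The fields $K_j$ commute with $SL_2(\R)$. Hence they commute with $D$ and $\bar D$, and their divergences and the functions $K_j\log\varpi$ depend only on $(x,P)$. Since $Dv=0$ and $\bar Dv=\bar v$, this gives (a).

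The group $GL_n(\R)$ acts smoothly on the bundle of closed discs, which gives the first claim in (b). At a real vector $v\in P$, the field $\sum v^jK_j$ moves $(x,v)$ along the geodesic flow if $T=L$ and fixes $(x,v)$ if $T=Y_k$.

For (c), the bracket of $\varpi L$ with its conjugate is $-(R(v,\bar v)v)\cdot\partial_v-(R(v,\bar v)\bar v)\cdot\partial_{\bar v}$, where $R$ is the curvature. The matrix $\varpi^{-2}R(v,\bar v)$ depends only on $(x,P)$. The bracket $[Y_k,\bar Y_k]$ arises from differentiating $\pi e_k$, and $\bar Y_k$ applied to a function of $P$ is $\varpi^{-1}$ times a linear form in $\bar v$. In both cases we get
\[
W_T=(\bar T\log\varpi)T+(B\bar v)\cdot\partial_{\bar v}
\]
with a matrix $B=B(x,P)$. Splitting $B\bar v$ into its components along $P^\perp$, $v$ and $\bar v$ gives~\eqref{eq:W}.
\end{proof}

\subsection{Carleman weights}

For a real function $\phi$ on $Z$ we set $H_T\phi=\re(\bar TT\phi+W_T\phi)$ and
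\begin{equation}
\cL\phi=
\begin{pmatrix}
H_L\phi&s^{-1}\overline{\bar DL\phi}\\
s^{-1}\bar DL\phi&s^{-2}\bar DD\phi
\end{pmatrix}.
\end{equation}

\begin{definition}[Carleman weight]
A real function $\phi\in C^\infty(\bar Z)$ is \emph{admissible} if its values on the boundary circles depend only on $x$ and the direction, and are constant along geodesics. It is a \emph{Carleman weight} if in addition $\cL\phi$ is uniformly positive definite.
\end{definition}

If $\phi$ is admissible, lemma~\ref{lma:fields}(b) shows that $\varpi T\phi=sm_T$ at the points~\eqref{eq:disc}, with $m_T$ smooth up to the boundary. By~\eqref{eq:D} and~\eqref{eq:W},
\begin{equation}
\label{eq:adm}
\bar DT\phi=s^{3/2}\partial_\mu m_T,\qquad\bar DD\phi=s^2\phi_{\mu\bar\mu},\qquad H_T\phi\in C^\infty(\bar Z).
\end{equation}
Thus $\cL\phi$ is bounded. In the supremum norm it depends continuously on the admissible pair $(\phi,\Gamma)$, with the $C^\infty$ topology on pairs. Note also that a Carleman weight is subharmonic on each disc.

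\section{A Carleman estimate}

Let $\phi$ be a Carleman weight and assume that $\Gamma$ is small. For $\tau\geq1$ and a large integer $N$ we put
\begin{equation}
\psi=\tau\phi+N\psi_0,\qquad\psi_0=-\log s+\frac{\abs x^2}{144},\qquad\omega=\tau+N\abs v^2.
\end{equation}
We have $\bar DD\psi_0=1$. Since $K_j\log s$ is smooth on $\bar Z$, we also have $\bar DT\psi_0=O(\abs v)$ and $H_T\psi_0=O(\abs v^2)$. If $\Gamma=0$, then $H_L\psi_0=\abs v^2/72$ and $\bar DL\psi_0=\bar v\cdot x/72$. Therefore $H_L\psi_0-\abs{\bar DL\psi_0}^2\geq c\abs v^2$ for small $\Gamma$. Combining this with~\eqref{eq:adm} and the superadditivity of Schur complements, we obtain
\begin{equation}
\label{eq:levi}
\bar DD\psi\geq N,\quad
\abs{H_T\psi}+\frac{\abs{\bar DT\psi}^2}{\bar DD\psi}\leq C\omega,\quad
H_L\psi-\frac{\abs{\bar DL\psi}^2}{\bar DD\psi}\geq c\omega.
\end{equation}
Here and below $c,C>0$ do not depend on $\tau$ or $N$.

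Let $\bT=e^\psi Te^{-\psi}$ and $\bD=e^\psi De^{-\psi}$. On each disc, the square integrable functions of type $j$ in the kernel of $\bD^*$ are the functions
\begin{equation}
\label{eq:kernel}
e^{-\psi}\varpi^j\bar g,\qquad\int\abs g^2s^{j-2}e^{-2\psi}\der a<\infty,
\end{equation}
where $g$ has degree $-j$ and is holomorphic in $\mu$. Let $\Pi$ be the orthogonal projection onto this space.

We use H\"ormander's estimate~\cite{Ho}: if $\Psi_{\mu\bar\mu}>0$ on the disc, the squared distance in $L^2(e^{-\Psi})$ from $g$ to the holomorphic functions is at most $\int\abs{\partial_{\bar\mu}g}^2e^{-\Psi}\Psi_{\mu\bar\mu}^{-1}\der a$. With $\Psi=2\psi-(j-2)\log s$ it gives, for $F$ of type $j\geq2$,
\begin{equation}
\label{eq:hormander}
\norm{\Pi F}^2\geq\norm F^2-\int\frac{\abs{\bD^*F}^2}{2\bar DD\psi}.
\end{equation}

Let $u$ be smooth on $V\times(\R^n\setminus0)$, homogeneous of degree $d\geq-1$, and compactly supported in $x$. Extend it by homogeneity to complex multiples of real vectors, and write $u^\sharp(\mu)=u(x,\zeta+\mu\bar\zeta)$ for $\abs\mu=1$. An \emph{extension} of $u$ is a regular function $U$ of degree $d$ with boundary values $u^\sharp$ so that $DU$ vanishes at the boundary to high order, depending on $N$. One extension is
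\begin{equation}
\label{eq:ext}
U(\varrho e^{i\theta})=\chi(\varrho)\sum_{j\leq J_0}\frac{(-i\log\varrho)^j}{j!}\partial_\theta^ju^\sharp(e^{i\theta}),
\end{equation}
where $J_0$ is large and $\chi$ is any cutoff equal to one near $\varrho=1$. We define
\begin{equation}
\cP u=\Pi\bigl(e^\psi\varpi^{-d}DU\bigr),
\end{equation}
a function of type $d+2$. By Stokes' theorem, on each disc and for each polynomial $g(\mu)$,
\begin{equation}
\label{eq:pairing}
\bigl(\cP u,e^{-\psi}\varpi^{d+2}\bar g\bigr)=\frac1{2i}\oint u^\sharp g\,\der\mu.
\end{equation}
Hence $\cP u$ does not depend on the extension. It vanishes on a disc exactly when $u^\sharp$ has no negative Fourier modes there, and in particular it vanishes if $u$ is a polynomial.

\begin{lemma}
\label{lma:carleman}
For $N$ large enough there is $C$ so that for all $\tau\geq1$ and all $u$ as above
\begin{equation}
\norm{\cP u}\leq C\norm{\cP((X+A)u)}.
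\end{equation}
\end{lemma}

\begin{proof}
Write $\alpha_0=e^\psi\varpi^{-d}DU$ and $\alpha=\Pi\alpha_0=e^{-\psi}\varpi^{d+2}\bar g$.

We first check that $g$ is regular. It belongs to the fixed Bergman space with weight $s^{2N+d}$. There it represents the functional~\eqref{eq:pairing} with respect to the inner product in~\eqref{eq:kernel}. The functional and the inner product depend smoothly on $(x,\zeta)$, so $g$ is a smooth function of $(x,\zeta)$ with values in that space. Replacing $\zeta$ by $e^{i\theta}\zeta$ only rotates $\mu$ and multiplies $g$ by a phase. Therefore all angular derivatives of $g$ and of its $(x,\zeta)$-derivatives lie in the Bergman space. Their Taylor coefficients decay rapidly, and $g$ is regular. In particular $\alpha=O(s^N)$, and no boundary terms appear below.

Next we compute $\Pi\bT\alpha$. Let $F$ be a function of the form~\eqref{eq:kernel} of type $d+3$, with regular holomorphic part and compact support in $x$. By lemma~\ref{lma:fields}(a), $\bT^*F$ is again of the form~\eqref{eq:kernel}, and so is $\bar bF$ for any linear coefficient $b$. Since $\alpha-\alpha_0$ is orthogonal to such functions, $\Pi\bT\alpha=\Pi\bT\alpha_0$ and $\Pi(b\alpha)=\Pi(b\alpha_0)$. Moreover
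\[
\bT\alpha_0=e^\psi\varpi^{-d-1}D(\varpi TU)-d\,(T\log\varpi)\alpha_0,
\]
and $\varpi TU$ is an extension of $Xu$ or of zero by lemma~\ref{lma:fields}(b). The entries of $\varpi^{-1}A(v)$ are linear coefficients and $Y_k\varpi=0$. We conclude that
\begin{equation}
\label{eq:equations}
\Pi\bY_k\alpha=0,\qquad\norm{\Pi\bL\alpha}\leq\norm{\cP((X+A)u)}+C\norm{v\alpha},
\end{equation}
where $\norm{v\alpha}^2=\int\abs v^2\abs\alpha^2$.

We now bound $\norm{\Pi\bT\alpha}$ from below. We have $\bD^*=-\bar D-\bar D\psi$ and $\bT^*=-\bar T-\bar T\psi-\bar b$. Using $[\bar D,T]=\bar T$ we find
\begin{align}
[\bD^*,\bT]&=\bT^*+2\bar DT\psi+\bar b,\label{eq:comm1}\\
[\bT^*,\bT]&=W_T-\bar W_T+2\re\bar TT\psi+T\bar b.\label{eq:comm2}
\end{align}
The divergence of $W_T$ is $O(\abs v^2)$, so
\[
((W_T-\bar W_T)\alpha,\alpha)=2\re(W_T\alpha,\alpha)+O(\norm{v\alpha}^2).
\]
By~\eqref{eq:W},
\[
W_T\alpha=(W_T\psi)\alpha+c_0\bT\alpha+\sum_kc_k\bY_k\alpha+c'\bD\alpha-\tfrac{d+2}2c''\alpha.
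\]
Since $\bD^*\alpha=0$, we have $(c'\bD\alpha,\alpha)=-((Dc')\alpha,\alpha)=O(\norm{v\alpha}^2)$. Thus, with $S=\sum_T\norm{\bT\alpha}$, equation~\eqref{eq:comm2} gives
\begin{equation}
\label{eq:bochner}
\norm{\bT\alpha}^2-\norm{\bT^*\alpha}^2=2\int(H_T\psi)\abs\alpha^2+O\bigl(\norm{v\alpha}(\norm{v\alpha}+S)\bigr).
\end{equation}

Apply~\eqref{eq:hormander} to $F=\bT\alpha$. Here $\bD^*F=[\bD^*,\bT]\alpha$ is given by~\eqref{eq:comm1}. Since $\bar DD\psi\geq N$, for $0<\delta<\frac12$ and $N\geq N(\delta)$ we get
\[
\norm{\Pi\bT\alpha}^2\geq\norm{\bT\alpha}^2-\delta\norm{\bT^*\alpha}^2-2(1+\delta)\int\frac{\abs{\bar DT\psi}^2}{\bar DD\psi}\abs\alpha^2-\norm{v\alpha}^2.
\]
Inserting $(1-\delta)$ times~\eqref{eq:bochner} yields
\begin{equation}
\label{eq:lower}
\begin{split}
\norm{\Pi\bT\alpha}^2\geq{}&\delta\norm{\bT\alpha}^2-C\norm{v\alpha}(\norm{v\alpha}+S)\\
&+2\int\Bigl((1-\delta)H_T\psi-(1+\delta)\frac{\abs{\bar DT\psi}^2}{\bar DD\psi}\Bigr)\abs\alpha^2.
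\end{split}
\end{equation}

By~\eqref{eq:levi} we can fix $\delta$ so that for $T=L$ the bracket in the integral is at least $c\omega/2$. For every $T$ it is at least $-C\omega$. Let $E^2=\int\omega\abs\alpha^2$, so that $\norm{v\alpha}\leq N^{-1/2}E$. Summing~\eqref{eq:lower} over $T$ and using $\Pi\bY_k\alpha=0$ gives $S\leq C(E+\norm{\Pi\bL\alpha})$. Then~\eqref{eq:lower} for $T=L$ gives
\[
\norm{\Pi\bL\alpha}^2\geq cE^2-CN^{-1/2}E\bigl(E+\norm{\Pi\bL\alpha}\bigr).
\]
For large $N$ this means that $E\leq C\norm{\Pi\bL\alpha}$. Finally we use~\eqref{eq:equations}, absorb the term $C\norm{v\alpha}$ into $E$, and note that $\norm\alpha\leq E$.
\end{proof}

\section{Carleman weights near the Euclidean model}
\label{sec:weights}

Write $x=(t,r,z)\in\R\times\R\times\R^{n-2}$. Let $P_0$ be the oriented $(t,r)$-plane, and set
\[
\Sigma=\{r\geq t^2-1,\ 5\leq\abs x\leq6\}.
\]

\begin{lemma}
\label{lma:weight}
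Let $\Theta$ be a closed set of real directions, none of them in $P_0$. If $\Gamma$ is small enough, there is a Carleman weight $\phi$ so that
\begin{enumerate}
\item[(a)] $\phi\leq0$ on all discs over $\Sigma$,
\item[(b)] $\phi<0$ at all boundary points with direction in $\Theta$, and
\item[(c)] $\phi>0$ on the open discs over a neighborhood of $(0,P_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\Gamma=0$. Then $W_L=0$, and any function of the oriented affine plane $x+P$ is annihilated by $L$, $D$ and their conjugates.

For $P$ near $P_0$, the slope $p=v^r/v^t$ identifies the disc with the upper half plane. Put $q=r-pt$. Choose a nonzero $\beta\in C_c^\infty((-1,1))$ with $\beta\geq0$, and let
\[
k(p)=\frac i\pi\int\frac{\beta(\xi)}{p-\xi}\der\xi,\qquad G=\re\bigl((1-q)k(p)\bigr).
\]
The function $k$ is holomorphic near $\infty$ and vanishes there, so $G$ is smooth on the closed discs. Its boundary values are $\beta(p)(1-q)$. Since $p$ and $q$ are annihilated by $L$ and $D$, we have $\cL G=0$. At $(0,P_0)$ the function $G$ is the Poisson integral of $\beta$, so $G\geq cs$ there.

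Let $\theta$ be a cutoff on the space of lines, equal to one near the lines of $P_0$ that meet $\bar V$. We take its support so small that the lines in it have directions outside $\Theta$, are not parallel to $\{t=r=0\}$, and satisfy $\abs z<1$ in $\bar V$. Define a smooth function of lines by
\[
\phi_0=\theta\,\beta(p)(1-q)-(1-\theta).
\]
It equals $-1$ near the lines with direction in $\Theta$, and it is nonnegative near the lines of $P_0$ through the origin. On a line in the closure of $\{\phi_0>0\}$ we have $\abs p\leq1$ and $q\leq1$. Its points in $\bar V\cap\{r\geq t^2-1\}$ then satisfy $\abs t\leq2$, $\abs r\leq3$ and $\abs z\leq1$, so the line misses $\Sigma$.

Choose $\phi'\in C^\infty(\bar Z)$ with boundary values $\phi_0$ and equal to $G$ when $x+P$ lies in a small neighborhood $\mathcal N$ of $P_0$. Let $\eta=-s(\Lambda_0-\abs x^2)$. The diagonal entries of $\cL\eta$ are $2s\abs v^2\geq4$ and $\Lambda_0-\abs x^2$, and the other entries are bounded independently of $\Lambda_0$. We fix $\Lambda_0$ so that $\cL\eta>0$. Let $\sigma\geq0$ be a smooth function of $x+P$ that vanishes at $P_0$ and equals one outside $\mathcal N$, and put
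\[
\phi^0=\phi'+(\delta+\Lambda\sigma)\eta.
\]
Then $\cL\phi^0=\cL\phi'+(\delta+\Lambda\sigma)\cL\eta$, where $\cL\phi'$ is bounded and vanishes over $\mathcal N$. Thus $\phi^0$ is a Carleman weight for $\delta>0$ and large $\Lambda$. For small $\delta$ we also have $\phi^0\geq cs/2$ on the disc over $(0,P_0)$.

Now let $\Gamma$ be small. Along each geodesic meeting $\bar V$, the function $\abs x^2$ has a unique nondegenerate minimum. Let $\kappa_\Gamma(x,v)$ be the tangent line, at that minimum, of the geodesic through $(x,v)$. The map $\kappa_\Gamma$ is smooth and constant along geodesics, and it tends to $\kappa_0$ in $C^\infty$ as $\Gamma\to0$. Extend $\phi_0\circ\kappa_\Gamma-\phi_0\circ\kappa_0$ into the discs radially with a fixed cutoff, and add it to $\phi^0$. The result $\phi$ is admissible and tends to $\phi^0$. By the continuity noted after~\eqref{eq:adm}, it is a Carleman weight for small $\Gamma$.

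The boundary values $\phi_0\circ\kappa_\Gamma$ are still $-1$ in the directions of $\Theta$, which is (b). They are nonpositive over $\Sigma$, so subharmonicity gives (a). They are nonnegative for $(x,P)$ in a fixed neighborhood of $(0,P_0)$. At each point of the closed disc over $(0,P_0)$, either $\phi^0>0$, or the point is on the boundary and $\phi^0$ has positive inward derivative. Both conditions are stable, and (c) follows by compactness.
\end{proof}

\section{X-ray tomography for affine connections}

\subsection{Local result}

We say that $u$ is a polynomial near a point of $TM$ if it agrees with one in a neighborhood of that point.

\begin{lemma}
\label{lma:local}
Let $F$ be a smooth function near $x_0$ with $F(x_0)=0$ and $\der F(x_0)\neq0$. Let $v_0\in\ker\der F(x_0)$ satisfy $\Hess F(v_0,v_0)>0$. Suppose that $u$ is smooth and homogeneous of degree $d\geq-1$ near $(x_0,v_0)$, and that
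\begin{itemize}
\item $f=(X+A)u$ is a polynomial, and
\item $u(x,v)=0$ whenever $F(x)>0$.
\end{itemize}
Then $u$ is a polynomial near $(x_0,v_0)$.
\end{lemma}

\begin{proof}
Take normal coordinates $(t,r,z)$ at $x_0$ with $v_0=\partial_t$ and $\der F(x_0)=-\der r$. Let $2a=\Hess F(v_0,v_0)$. Substitute $(\ell t,a\ell^2r,\ell^{3/2}z)$ for $(t,r,z)$ and divide $F$ by $a\ell^2$. As $\ell\to0$, we have $F\to t^2-r$ in $C^\infty$ on compact sets. Each Christoffel symbol is multiplied by a bounded factor and vanishes at the origin, so $\Gamma\to0$ as well. For small $\ell$, the function $u$ is defined on any given ball and any given compact set of directions with $v^t\neq0$. The polynomial $f$ vanishes where $F>0$.

We extend $u$ over $\bar V$ to all directions in
\[
\Omega=\{\abs{v^z}<\max(\abs{v^t},\abs{v^r})\}.
\]
It is already defined where $\abs{v^t}>\abs{v^r}/200$. Where $\abs{v^t}<\abs{v^r}/100$, solve $(X+A)u=f$ with $u=0$ for $r\leq-1$. Along these geodesics $F$ increases as $r$ decreases, so this solution also vanishes where $F>0$. The two definitions agree on the overlap by uniqueness for the transport equation.

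Let $\chi_0\in C_c^\infty(V)$ equal one for $\abs x\leq5$. Let $\chi_1$ be a function of the direction, supported in $\Omega$ and equal to one near the directions in $P_0$. Then $\tilde u=\chi_0\chi_1u$ satisfies
\[
(X+A)\tilde u=\chi_0f+e,\qquad e=\chi_0(\chi_1-1)f+X(\chi_0\chi_1)u.
\]
At each point of $\supp e$, either $x\in\Sigma$ or the direction lies in $\Theta=\supp(1-\chi_1)$. Fix $\ell$ small and let $\phi$ be the weight of lemma~\ref{lma:weight}. By (a) and (b), the extension~\eqref{eq:ext} of $e$ can be taken with support in $\{\phi\leq0\}$. Hence $\norm{\cP e}$ is bounded as $\tau\to\infty$. Since $\cP(\chi_0f)=0$, lemma~\ref{lma:carleman} shows that $\norm{\cP\tilde u}$ is bounded too.

Let $O$ be a small neighborhood of $(0,P_0)$ on which (c) holds and $\tilde u^\sharp=u^\sharp$. For any polynomial $g(\mu)$, equation~\eqref{eq:pairing} gives
\[
\int_O\Bigl\lvert\oint u^\sharp g\,\der\mu\Bigr\rvert\leq C\Bigl(\int_O\int\abs g^2s^{2N+d}e^{-2\tau\phi}\der a\Bigr)^{1/2}.
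\]
The right side tends to zero by dominated convergence. Thus $u^\sharp$ has no negative Fourier modes over $O$. The same argument applies to $\bar u$, and $(\bar u)^\sharp=\mu^d\overline{u^\sharp}$. Therefore $u^\sharp$ is a polynomial in $\mu$ of degree at most $d$.

We have shown that for $x$ near $x_0$, the restriction of $u(x,\cdot)$ to each plane near $P_0$ is a polynomial. In the chart $v^t=1$ this gives $(\xi\cdot\partial_v)^{d+1}u=0$ near $v_0$ for an open set of vectors $\xi$. Hence all derivatives of order $d+1$ vanish there, and $u$ is a polynomial near $(x_0,v_0)$.
\end{proof}

\subsection{The key theorem}

Let $Y\subset\R^{n-1}$ be bounded and open, and let $\nabla$ and $A$ be defined near $[0,1]\times\bar Y$. We call this set a \emph{tube} if its \emph{leaves} $r\mapsto(r,y)$ are geodesics up to parametrization and have no conjugate points.

\begin{theorem}
\label{thm:key}
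Let $f$ be a polynomial of degree $m\geq0$ on a tube, compactly supported in $(0,1)\times Y$. Suppose that $I_Af=0$ on all geodesics crossing the tube that are sufficiently $C^1$-close to a leaf. Then $f=(X+A)h$ for a polynomial $h$ of degree $m-1$. Moreover, $h$ vanishes at every point from which one of the two halves of the leaf misses $\supp f$.
\end{theorem}

\begin{proof}
Let $\gamma_{y,k}$ be the geodesic starting at $(0,y)$ with slope $\der y/\der r=k$,parametrized by $r$. Choose $\delta>0$ so that the following hold for $\abs k\leq2\delta$:
\begin{itemize}
\item each point $x$ of the tube lies on exactly one $\gamma_{y,k}$, with $y=y(x,k)$ smooth,
\item these geodesics have no conjugate points and $I_Af$ vanishes on them, and
\item those meeting $\supp f$ stay in $[0,1]\times Y$.
\end{itemize}
Along them solve $(X+A)u=f$ with $u=0$ at $r=0$. Then $u$ is smooth and homogeneous of degree $m-1$, and it vanishes near both ends of the tube.

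Call $\gamma_{y,k}$ \emph{good} if $u$ is a polynomial near every point of its lift to $TM$, and \emph{bad} otherwise. It suffices to prove that all leaves are good, for then we can take $h$ to be this polynomial. Suppose that some leaf is bad. The bad pairs $(y,k)$ with $\abs k\leq\delta$ form a compact set. For a large constant $C$, let
\[
M_0=\max\{y^1-C\abs k^2;\ \gamma_{y,k}\text{ is bad},\ \abs k\leq\delta\},
\]
attained at $\gamma=\gamma_{y_0,k_0}$. Then $\abs{k_0}<\delta/2$ if $C$ is large. Define
\begin{equation}
F(x)=\max_{\abs k\leq\delta}\bigl(y^1(x,k)-C\abs k^2\bigr)-M_0.
\end{equation}
For large $C$ the function of $k$ here is strictly concave and has an interior maximum $k(x)$. Thus $k(x)$ and $F$ are smooth, and $\der F=\der_xy^1(x,k(x))\neq0$.

If $F(x)>0$, the geodesic through $x$ with parameter $k(x)$ is good. So $u$ agrees with a polynomial $h_*$ near its tangent vector at $x$. This defines a smooth polynomial $h_*$ on $\{F>0\}$. It satisfies $(X+A)h_*=f$ and vanishes near both ends of the tube.

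Next we study $F$ along $\gamma$. Let $G(r)=\partial_ky^1(\gamma(r),k_0)$. Since $y(\gamma(r),k_0)=y_0$, we have
\begin{equation}
\label{eq:Fgamma}
F(\gamma(r))\geq c\abs{G(r)-2Ck_0}^2,
\end{equation}
and $F(\gamma(r))=0$ exactly when $G(r)=2Ck_0$. The vector $G(r)$ is the first row of the matrix $B(r)=\partial_ky(\gamma(r),k_0)$. The transversal Jacobi fields vanishing at $r$ are those with initial data $(\delta y,\delta k)=(B(r)\xi,\xi)$. As there are no conjugate points, $B(r_1)-B(r_2)$ is invertible for $r_1\neq r_2$. The matrix $B'(r)$ is invertible too, because a nontrivial Jacobi field has no double zero. Hence $G$ is an injective immersion. By~\eqref{eq:Fgamma}, the function $F\circ\gamma$ is nonnegative and has at most one zero, at which its second derivative is positive.

It follows that on each geodesic near $\gamma$ the set $\{F\leq0\}$ is an interval, possibly empty. From any point outside this interval, one half of the geodesic reaches an end of the tube within $\{F>0\}$. Along that half $(X+A)(u-h_*)=0$. Therefore
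\begin{equation}
\label{eq:outside}
u(x,v)=h_*(x,v)\quad\text{for $(x,v)$ near the lift of $\gamma$ with $F(x)>0$}.
\end{equation}
Since $\gamma$ is bad, $F$ must have a zero $x_0$ on $\gamma$, and $u$ fails to be a polynomial near the tangent vector $(x_0,v_0)$. In particular $x_0$ is not an endpoint.

Let $h_0$ be the Taylor polynomial of $u$ along the tangent field of the geodesics $\gamma_{y,k_0}$. By~\eqref{eq:outside}, $u-h_0$ vanishes near $(x_0,v_0)$ wherever $F>0$. Lemma~\ref{lma:local} now shows that $u-h_0$ is a polynomial near $(x_0,v_0)$, a contradiction.
\end{proof}

\subsection{Corollaries}
\label{sec:cor}

Theorem~\ref{thm:key} is a limited angle result, and it applies to timelike geodesics.

\begin{corollary}
Let $g=-\der r^2+g_r$ on $\R\times\R^{n-1}$, where $g_r$ is any smooth family of Riemannian metrics. Let $f$ be a symmetric tensor field compactly supported in $0<r<1$. Suppose that $I_Af=0$ on all geodesics from $r=0$ to $r=1$ that are sufficiently $C^1$-close to the lines $y=\mathrm{const}$. Then $f=(X+A)h$ with $h$ compactly supported.
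\end{corollary}

\begin{proof}
The lines $y=\mathrm{const}$ are geodesics, and their transversal Jacobi fields satisfy $(g_r\,\delta y')'=0$. The matrix $\int_a^bg_r^{-1}\der r$ is positive definite for $a<b$, so there are no conjugate points.
\end{proof}

The next corollary applies to piecewise constant functions as in~\cite{ILS}, without prior knowledge of the tiling.

\begin{corollary}
Let $(M,\nabla)$ be simple. If $f\in L^2(M)$ integrates to zero over almost all geodesics, then $f=0$.
\end{corollary}

\begin{proof}
Extend $f$ by zero. For a family of curves without conjugate points that covers all directions, the normal operator of the X-ray transform is an elliptic pseudodifferential operator~\cite{FSU}. Thus $f$ is smooth and theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Proof of theorem~\ref{thm:main}}

We first make $f$ vanish to infinite order at the boundary. Choose coordinates $(y,\rho)$ near $\partial M=\{\rho=0\}$ in which the $\rho$-lines are inward geodesics. For directions near $\partial_\rho$, solve $(X+A)u=f$ with $u=0$ on $\partial M$. Let $h_0$ be the Taylor polynomial of $u$ along $\partial_\rho$, cut off away from the boundary. Then $h_0|_{\partial M}=0$, and we may replace $f$ by $f-(X+A)h_0$. By section~\ref{sec:poly}, near the boundary the new $f$ depends only on the tangential components of $v$.

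Suppose that $f=\rho^jf_j(y,v)+O(\rho^{j+1})$. Consider the geodesic through $(y,\eps^2)$ with nonzero tangential velocity $v$. By strict convexity $\rho(t)=\eps^2-ct^2+O(\eps^3)$ along it, with $c>0$. Hence
\[
0=I_Af=\eps^{2j+1}\bigl(c_jf_j(y,v)+O(\eps)\bigr),\qquad c_j>0,
\]
and $f_j=0$. By induction $f$ vanishes to infinite order on $\partial M$, so its extension by zero is smooth on $M'$. We extend $A$ arbitrarily.

Take a point $x_1\in M'\setminus M$. Since $M$ is convex, two opposite rays from $x_1$ cannot both meet $M$. The directions of the rays meeting $M$ therefore form a compact proper subset of the sphere, which lies in one chart. After reparametrizing the rays, polar coordinates at $x_1$ give a tube containing $M$ in its interior. Theorem~\ref{thm:key} gives $f=(X+A)h$. From each point outside $M$, one half of the leaf misses $M$. Thus $h$ vanishes outside $M$ and hence on $\partial M$. This completes the proof.

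\section{General weights}

Let $K\subset\operatorname{int}M$ be a compact smooth domain, with a defining function $\rho$ that is positive exactly in its interior. We call $K$ a \emph{saddle domain} if at every $x\in\partial K$ the form $\Hess\rho$ is positive definite on some $(n-2)$-dimensional subspace of $T_x\partial K$. Geodesics tangent to this subspace bend into $K$.

\subsection{A kernel in every saddle domain}

\begin{lemma}
\label{lma:kernel}
If a simple $(M,\nabla)$ contains a saddle domain $K$, then there are $w$ and $f$ as in theorem~\ref{thm:counter}, with $\supp f\subset K$.
\end{lemma}

\begin{proof}
Write $I$ for the unweighted transform, viewed as a function on the unit sphere bundle of an auxiliary metric. The \emph{depth} of a geodesic is the maximum of $\rho$ on it.

Choose functions $\theta_j$ and $\Phi_j$, $1\leq j\leq J$, so that $\sum\theta_j^2=1$ near $\partial K$ and $\Hess\rho$ is positive definite on $\ker\der\Phi_j\cap\ker\der\rho$ over $\partial K\cap\supp\theta_j$. A geodesic through such a point with $\der\Phi_j(v)=0$ enters the interior of $K$, whether or not it is tangent to $\partial K$. By compactness there is $\delta>0$ so that along every geodesic of depth at most $\delta$,
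\begin{equation}
\label{eq:nonres}
\abs{\der\Phi_j(\dot\gamma)}\geq\delta\abs{\dot\gamma}\quad\text{in }K\cap\supp\theta_j.
\end{equation}
We take $\delta$ so small that $\sum\theta_j^2=1$ where $0\leq\rho\leq\delta$.

Let $\chi\in C_c^\infty((\frac14,2))$ equal one on $[\frac12,1]$. For a large $\Lambda\geq4$ put $\lambda_l=\Lambda^{Jl}$ and $\eps_l=\lambda_l^{-l}$, and define
\begin{equation}
f_1=\sum_{l\geq k_0}\sum_{j=1}^J\eps_l\,\chi(2^l\rho)\,\theta_j\cos(\lambda_l\Lambda^j\Phi_j).
\end{equation}
This function is smooth, and for large $k_0$ it is supported in $\{0\leq\rho\leq\delta/4\}$. Any two distinct frequencies in the sum differ by a factor of at least $\Lambda$. By~\eqref{eq:nonres} we can fix $\Lambda$ so that the following holds along geodesics of depth at most $\delta$: each phase, and the sum and difference of any two distinct phases, has derivative comparable to the largest frequency involved.

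Let $\gamma$ have depth in $(0,\delta]$, and let $k\geq k_0$ be the smallest integer with $2^{-k}$ at most this depth. Then $\gamma$ meets only the layers with $l\geq k-2$, and $\eps_{k-2}\leq\lambda_k^4\eps_k$. Each integration by parts along $\gamma$ in layer $l$ gains a factor $O(\lambda_l^{-1/2})$. For all $\nu$ and $N$ we therefore have, at $\gamma$,
\[
\abs{\partial^\nu If_1}\leq C_{\nu,N}\,\eps_k\lambda_k^{-N},\quad
\abs{\partial^\nu f_1}\leq C_\nu\eps_k\lambda_k^{\nu+4},\quad
\abs{\partial^\nu I(f_1^2)}\leq C_\nu\eps_k^2\lambda_k^{\nu+8},
\]
where $\partial^\nu$ denotes any derivative of order $\nu$.

The geodesic spends time at least $c2^{-k}$ in $\{2^{-k-1}\leq\rho\leq2^{-k}\}$, and the oscillating terms of $f_1^2$ contribute $O(\eps_k^2\lambda_k^{-N})$. Hence $I(f_1^2)\geq c\eps_k^2/\lambda_k$ if $k_0$ is large. Consequently
\[
w_1=1-f_1\,\frac{If_1}{I(f_1^2)}
\]
satisfies $\abs{\partial^\nu(w_1-1)}\leq C_\nu\lambda_k^{-1}$ along $\gamma$. The constants do not depend on $k_0$, so $w_1\geq\frac12$ for large $k_0$. All derivatives of $w_1-1$ tend to zero with the depth. Thus $w_1$ extends smoothly by the value one to geodesics missing the interior of $K$. By construction $I(w_1f_1)=0$. In particular $f_1$ takes both signs on every geodesic of depth in $(0,\delta]$.

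Let $f=f_1+f_0(\rho)$, where $f_0\in C_c^\infty((\delta/2,\delta))$ takes both signs. Then $f$ takes both signs on every geodesic of positive depth. Given such a geodesic, choose smooth bumps $g_\pm\geq0$ that meet it and are supported where $\pm f>0$. For large $a$ and nearby geodesics, the weight
\[
1+ag_+-\frac{I((1+ag_+)f)}{I(g_-f)}\,g_-
\]
is smooth and positive, and $f$ integrates to zero against it. On geodesics of depth less than $\delta/2$ the weight $w_1$ has the same property. All these weights are independent of the parametrization. We glue them with a partition of unity on the space of unoriented geodesics, which preserves positivity and the vanishing of the integrals.
\end{proof}

\subsection{Simple connections with saddle domains}

\begin{lemma}
\label{lma:saddle}
For every $n\geq3$ there is a simple connection on $\overline{B(0,2)}\subset\R^n$ for which the closed unit ball is a saddle domain.
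\end{lemma}

\begin{proof}
We first find a periodic vector field $V_0$ on $\R^n$ whose symmetrized differential has at least $n-1$ positive eigenvalues at every point. This is an open differential relation on the torus, with the identity matrix as a formal solution. By Gromov's convex integration theorem~\cite{EM} it has a solution if it is ample. This means that once the differential is fixed on a hyperplane, each component of the allowed set has the whole remaining affine space as its convex hull.

To check this, let $Q_0$ be the fixed symmetric form on the hyperplane. The last column $(b,c)$ of the symmetric matrix is free. If $Q_0$ is positive definite, every choice is allowed. If $Q_0$ has fewer than $n-2$ positive eigenvalues, none is. Otherwise it has exactly one eigenvalue $\nu\leq0$. Eliminating the positive part leaves a matrix
\[
\begin{pmatrix}\nu&b_1\\b_1&c-q(b')\end{pmatrix},
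\]
where $q$ is a quadratic form in the other components $b'$ of $b$. This matrix must have a positive eigenvalue. The allowed set is path connected, since one can increase $c$ within it until $c>q(b')$. It contains $(b_1\pm a,b',c)$ for large $a$, so its convex hull is everything.

After scaling, we may assume that $\der V_0(v)\cdot v\geq2\abs v^2$ on a hyperplane at each point. Let $\chi(x)$ equal one near the unit sphere and be supported in the shell $\abs{\abs x-1}<\delta$. Define matrices $E(x)$ by
\[
E(x)\xi=\xi-\Lambda^{-1}\chi(x)\bigl(V_0(\Lambda x)\cdot\xi\bigr)x.
\]
For $\Lambda\geq\Lambda(\delta)$ we have $\abs{E-\mathrm{Id}}\leq\delta$ and $\abs{\der E}\leq C$, with $C$ independent of $\delta$. The solutions of $\dot x=E(x)\xi$ with constant $\xi$ satisfy $\ddot x=(\partial_{\dot x}E)E^{-1}\dot x$. They are thus the geodesics of a torsion-free connection on $\R^n$, which is flat outside the shell.

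For $\abs\xi=1$ such a curve stays within $O(\delta)$ of a line, so it spends time $O(\sqrt\delta)$ in the shell. Its derivative $\eta(t)$ with respect to $\xi$, at a fixed initial point, solves $\dot\eta=E+(\partial_\eta E)\xi$ with $\eta(0)=0$. Gr\"onwall's inequality gives $\abs{\eta(t)-t\,\mathrm{Id}}\leq C\sqrt\delta\,t$. By homogeneity, the differential of $\xi\mapsto x(1)$ is uniformly close to the identity. Hence every exponential map is a diffeomorphism of $\R^n$. Geodesics are straight near and outside $\partial B(0,2)$, so the closed ball is simple.

Finally let $\rho=(1-\abs x^2)/2$. For $v$ tangent to the unit sphere,
\[
\Hess\rho(v,v)=-\abs v^2+\der V_0(\Lambda x)(v)\cdot v+O(\delta)\abs v^2.
\]
This is positive definite on the intersection of two hyperplanes, which has dimension at least $n-2$.
\end{proof}

\subsection{Proof of theorem~\ref{thm:counter}}

The first claim follows from lemmas~\ref{lma:kernel} and~\ref{lma:saddle}. Amar~\cite[Section~3]{Am} constructs a simple Riemannian metric on the three-dimensional ball, together with a smaller ball whose boundary has a direction of negative second fundamental form at every point. The smaller ball is a saddle domain, so lemma~\ref{lma:kernel} gives the second claim.

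\end{document}
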